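\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\av}[1]{\langle #1\rangle}
\title{Universality in random graphs up to a constant factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a family of bounded-degree graphs on at most $n$ vertices, let $p^*$ be the least $p$ such that $n^{v(F)-1}p^{e(F)}\ge\log n$ for all their connected subgraphs $F$. For classes closed under subgraphs and disjoint unions, $G_{n,p}$ is unlikely to contain the whole family unless $p=\Omega(p^*)$. We show that $p=O(p^*)$ suffices for every family of almost-spanning graphs, and for every family of spanning graphs of at most exponential growth. For arbitrary spanning families $p=O(p^*\log n)$ suffices. This determines the spanning universality threshold for every such class that excludes a minor; for planar graphs it is $n^{-1/3}$. It also shows that $n^{-1/d}$ is the threshold for containing all almost-spanning $d$-degenerate graphs of bounded degree. The proofs rest on a polynomial identity satisfied by all $H$-free graphs.
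\end{abstract}

\section{Introduction}

Much of the theory of the binomial random graph $G_{n,p}$ has been driven by the problem of finding spanning subgraphs in it. After the general bounds of Alon and F\"uredi \cite{AF} and Riordan \cite{Rio}, thresholds were found for clique factors by Johansson, Kahn and Vu \cite{JKV} and for bounded-degree trees by Montgomery \cite{Mon}. The resolution of the Kahn--Kalai conjecture \cite{FKNP,PP} now locates the threshold of any single graph up to a logarithmic factor.

Far less is known about containing many graphs at once. A graph is \emph{$\cH$-universal} if it contains a copy of every member of the family $\cH$. The most studied family is $\cH(n,\Delta)$, which consists of the graphs with at most $n$ vertices and maximum degree at most $\Delta$. Its universality threshold is conjectured to be that of a $K_{\Delta+1}$-factor, namely $n^{-2/(\Delta+1)}(\log n)^{2/(\Delta(\Delta+1))}$. Alon et al.\ \cite{ACKRRS} and Dellamonica, Kohayakawa, R\"odl and Ruci\'nski \cite{DKRR} reached the exponent $-1/\Delta$ for almost-spanning and spanning graphs, respectively. Conlon, Ferber, Nenadov and \v Skori\'c \cite{CFNS} improved the former to $-1/(\Delta-1)$, and Ferber and Nenadov \cite{FN} improved the latter to $-1/(\Delta-1/2)$.

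Ferber and Nenadov also considered the family $\cH(n,d,\Delta)$ of $d$-degenerate members of $\cH(n,\Delta)$. They obtained the exponent $-1/(2d)$ and asked whether $n^{-1/d}$ suffices up to logarithmic factors. For almost-spanning graphs such a bound is due to Conlon and Nenadov (see \cite{Nen}).

The strongest general result is a recent one of Campos, Morris, Morris and Riordan \cite{CMMR}, based on a container theorem of Campos and Cheng \cite{CC}. They show that for $p\ge n^{-1/\lambda+\eps}$ the random graph contains all bounded-degree spanning graphs of $2$-density at most $\lambda$. This gives $n^{-2/(\Delta+2)+\eps}$ for $\cH(n,\Delta)$ and $n^{-1/d+\eps}$ for $\cH(n,d,\Delta)$. They also argue that the $1$-density should take the place of the $2$-density. As far as we know, the exact order of a spanning universality threshold has been found only for trees \cite{Mon}, graphs of maximum degree two \cite{FKL}, and some close relatives \cite{CLZ}.

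We prove bounds in terms of the $1$-density which, in many cases, lose only a constant factor. For a connected graph $F$ with at least one edge, let
$$
\mu_p(F)=n^{v(F)-1}p^{e(F)}.
$$
This is essentially the expected number of copies of $F$ through a given vertex of $G_{n,p}$. For $\cH\subseteq\cH(n,\Delta)$ let
$$
p^*(\cH)=\max_F\,\bigl(n^{1-v(F)}\log n\bigr)^{1/e(F)},
$$
where $F$ ranges over the connected subgraphs of members of $\cH$. Our first result applies to all graphs that leave some room.

\begin{theorem}\label{thm:almost}
For every $\Delta$ there is a constant $C$ such that the following holds for all $1\le m\le n$ and $p>0$. If $P\ge Cp$, then with probability at least $1-n^{-n}$ the graph $G_{n,P}$ contains every $H\in\cH(n-m,\Delta)$ whose connected subgraphs all satisfy $\mu_p(F)\ge(n/m)^{4\Delta}\log n$.
\end{theorem}

In particular, for fixed $\delta>0$, density $O(p^*(\cH))$ is enough for every $\cH\subseteq\cH((1-\delta)n,\Delta)$. Our main result concerns spanning graphs. Say that $\cH$ has \emph{growth at most $D$} if, for every $k$, its members contain between them at most $D^k$ non-isomorphic connected subgraphs with $k$ edges.

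\begin{theorem}\label{thm:main}
For every $\Delta$ there is a constant $C$ such that the following holds. If $\cH\subseteq\cH(n,\Delta)$ has growth at most $D\ge3$ and
$$
P\ge C\,p^*(\cH)\log D,
$$
then $G_{n,P}$ is $\cH$-universal with probability at least $1-1/D$.
\end{theorem}

Every family has growth at most $n^2$, so $O(p^*(\cH)\log n)$ always suffices. For $\cH(n,\Delta)$ this is $\log n$ times the conjectured threshold. For families of bounded growth nothing is lost, and we obtain new proofs of the thresholds for clique factors \cite{JKV} and for tree universality \cite{Mon}. More generally, we have the following.

\begin{corollary}\label{cor:classes}
Let $\cC$ be a class of graphs of maximum degree at most $\Delta$ which contains an edge and is closed under subgraphs and disjoint unions. Let $\cC_n$ consist of its members with at most $n$ vertices.
\begin{enumerate}
\item[(a)] The threshold for $\cC_n$-universality is $\Omega(p^*(\cC_n))$ and $O(p^*(\cC_n)\log n)$.
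\item[(b)] If some fixed graph is a minor of no member of $\cC$, then $p^*(\cC_n)$ is a threshold.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:examples}
Let $d\ge2$ and $\Delta\ge2d$.
\begin{enumerate}
\item[(a)] The universality threshold for the members of $\cH(n,\Delta)$ of treewidth at most $d$ is $n^{-1/d}$. If $\Delta\ge6$, the threshold for its planar members is $n^{-1/3}$.
\item[(b)] The universality threshold for $\cH(n-n^{1-1/(10\Delta)},d,\Delta)$ is $n^{-1/d}$.
\item[(c)] For a suitable constant $C$ and $P\ge Cn^{-1/d}\log n$, the graph $G_{n,P}$ is $\cH(n,d,\Delta)$-universal with high probability.
\end{enumerate}
\end{corollary}

Part (c) answers the question of Ferber and Nenadov in the form in which it was asked. For spanning classes of superexponential growth, such as $\cH(n,\Delta)$ and $\cH(n,d,\Delta)$, our upper and lower bounds still differ by a factor of $\log n$.

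We never construct an embedding. Instead we find a polynomial which vanishes on all $H$-free graphs, and show that it is close to $1$ on the random graph. The polynomial is written in the orthogonal basis of signed subgraph counts (see Janson \cite{Jan}). It is built by inverting a generating function with the heaps of Cartier and Foata \cite{CF} and Viennot \cite{Vie}. This inversion also lies behind the connection between lattice gases and the Local Lemma \cite{SS}, and our argument may be viewed as a signed version of that lemma.

Section~\ref{sec:prelim} contains notation and two simple lemmas. The identity is derived in Section~\ref{sec:identity}. We prove Theorem~\ref{thm:almost} in Section~\ref{sec:almost}, Theorem~\ref{thm:main} in Section~\ref{sec:span}, and the corollaries in Section~\ref{sec:classes}. We finish with an open problem.

\section{Notation and preliminaries}\label{sec:prelim}

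Throughout, $\Delta\ge1$ is fixed, $n$ is large and logarithms are natural. We write $O(1)^K$ for a quantity bounded by $C^K$, where $C$ depends only on $\Delta$. For $P\ge1$ we put $G_{n,P}=K_n$. We use the bound $(n)_k=n(n-1)\cdots(n-k+1)\ge(n/\ee)^k$ for $k\le n$.

Subgraphs have no isolated vertices and are identified with their edge sets. Connected graphs have at least one edge. The number of embeddings of $J$ into $M$ is denoted by $\inj(J,M)$. In a graph of maximum degree $\Delta$, a vertex lies in at most $\Delta^{2k}$ connected subgraphs with $k$ edges. A connected graph with $k$ edges has at most $\Delta^k$ embeddings into such a graph once the image of one vertex is fixed.

\subsection{Polynomials}

Take a variable $y_e$ for each edge $e$ of $K_n$, and put $x_e=1+y_e$. For a set or multiset $S$ of edges, write $y^S$ and $x^S$ for the corresponding products. For a graph $M$ with at most $n$ vertices, let
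$$
\av M=\E_\phi\, y^{\phi(M)},
$$
where $\phi\colon V(M)\to[n]$ is a uniformly random injection. Thus $\av\emptyset=1$. If $v(M)>n$ we put $\av M=0$.

Let $\cI_H$ be the ideal generated by the monomials $x^{H'}$, where $H'$ ranges over the copies of $H$ in $K_n$. The \emph{value} of a polynomial at $G=G_{n,P}$ is obtained by substituting $x_e=\mathbf 1[e\in G]/P$. If $G$ is $H$-free, then every element of $\cI_H$ has value $0$.

The following moment bound is an elementary relative of hypercontractivity for global functions \cite{KLLM}.

\begin{lemma}\label{lem:moment}
Let $g=\sum_Sa_Sy^S$, where $S$ ranges over sets of $K$ edges. Suppose that $\sum_{S\supseteq J}|a_S|\le Ap^{|J|}$ for every edge set $J$. Let $r\ge2$ be even, $L\ge1$ and $P=Lrp\le1$. Then the value of $g$ at $G_{n,P}$ satisfies $\E g^r\le(A\ee^KL^{-K/2})^r$.
\end{lemma}

\begin{proof}
Expand $g^r$ as a sum over $(S_1,\dots,S_r)$ and let $J_i=S_i\cap(S_1\cup\dots\cup S_{i-1})$. We have $\E y_e=0$ and $\E|y_e|^k\le P^{1-k}$ for $k\ge2$. So $\E\prod_iy^{S_i}$ vanishes unless every edge of the union is covered at least twice. In that case $\sum_i|J_i|\ge rK/2$ and
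$$
\Bigl|\E\prod_iy^{S_i}\Bigr|\le P^{-\sum_i|J_i|}\le L^{-rK/2}\prod_i(rp)^{-|J_i|}.
$$
For fixed $S_1,\dots,S_{i-1}$ with union $W$,
$$
\sum_{S_i}|a_{S_i}|(rp)^{-|J_i|}\le\sum_{J\subseteq W}Ar^{-|J|}\le A(1+1/r)^{rK}\le A\ee^K .
$$
Summing over $S_r,S_{r-1},\dots,S_1$ in turn proves the lemma.
\end{proof}

\subsection{Falling factorials}

We need to write $1/(m)_a$ in a multiplicative form. The short calculation is in the appendix.

\begin{lemma}\label{lem:kappa}
For every $m\ge1$ there are numbers $0\le\kappa_s\le(4\ee)^sm^{1-2s}$, $s\ge1$, such that for all $a\le m$,
$$
\frac1{(m)_a}=\sum_{\sigma\in S_a}\ \prod_{\text{cycles }Z\text{ of }\sigma}\kappa_{|Z|}.
$$
\end{lemma}

\section{An identity for $H$-free graphs}\label{sec:identity}

In this section $H$ is a graph with exactly $n$ vertices and maximum degree at most $\Delta$. We call its vertices \emph{sites}, to distinguish them from the vertices of other graphs. We also fix an independent set $Y$ of sites and an integer $m\ge1$.

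The average of the generators of $\cI_H$ is $\sum_{F\subseteq H}\av F$. Its constant term is $1$, and the second moment method amounts to showing that the rest is small. This fails for us because $H$ has about $\binom nc$ subgraphs with $c$ small components. We therefore cancel such terms against other elements of $\cI_H$, obtained by drawing an extra graph $M$ on $Y$. This creates new terms, which are cancelled in the same way, and so on. The definitions below keep track of this process.

\subsection{Steps}

\begin{definition}
Let $M$ be a graph without isolated vertices. A \emph{step} $\gamma$ on $M$ consists of
\begin{itemize}
\item a subgraph $F\subseteq H$, possibly empty, whose components are called \emph{pieces};
\item a set $\Lambda\subseteq V(F)\cap Y$ of \emph{links}, each marked \emph{real} or \emph{virtual}, and an injection $\lambda\colon\Lambda\to V(M)$;
\item a permutation $\sigma$ of $\Lambda$.
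\end{itemize}
Its \emph{result} $M\oplus\gamma$ is obtained from the disjoint union of $M$ and $F$ by identifying each real link $z$ with $\lambda(z)$. Its \emph{weight} is
$$
w(\gamma)=(-1)^{\#\text{virtual links}}\prod_{\text{cycles }Z\text{ of }\sigma}\kappa_{|Z|}.
$$
\end{definition}

Since $Y$ is independent, $M\oplus\gamma$ is a simple graph.

\begin{lemma}\label{lem:step}
If $|Y|=m$ and $v(M)\le m$, then $\sum_\gamma w(\gamma)\av{M\oplus\gamma}\in\cI_H$, where the sum is over all steps on $M$.
\end{lemma}

\begin{proof}
Let $\iota\colon V(M)\to Y$ be a uniformly random injection, and let $\phi\colon V(H)\to[n]$ be an independent uniformly random bijection. As $\iota(M)$ and $H$ share no edge,
$$
\sum_{F\subseteq H}\E_\iota\av{\iota(M)\cup F}=\E\bigl[y^{\phi(\iota(M))}x^{\phi(H)}\bigr]\in\cI_H .
$$
Fix $F$. For a partial injection $\lambda$ from $V(F)\cap Y$ to $V(M)$, let $g(\lambda)=\av{M_\lambda}$, where $M_\lambda$ is obtained by gluing $F$ to $M$ along $\lambda$. Let $\lambda_\iota$ be the restriction of $\iota^{-1}$ to $V(F)$. By M\"obius inversion,
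$$
\av{\iota(M)\cup F}=g(\lambda_\iota)=\sum_{\lambda\subseteq\lambda_\iota}\ \sum_{\lambda'\subseteq\lambda}(-1)^{|\lambda\setminus\lambda'|}g(\lambda').
$$
Now take expectations, use $\Pr[\lambda\subseteq\lambda_\iota]=1/(m)_{|\lambda|}$, and apply Lemma~\ref{lem:kappa}. The real links are the sites in the domain of $\lambda'$.
\end{proof}

\subsection{Diagrams}

Two pieces of a step are \emph{tied} if some cycle of $\sigma$ meets both. A \emph{move} is a non-empty step whose pieces are connected by ties. Every step splits uniquely into moves, and its weight is the product of their weights.

Consider a sequence of moves, each applied to the result of the previous one, starting from the empty graph. Pieces of different moves are regarded as different, even if they are the same subgraph of $H$. A \emph{slot} is a piece together with one of its sites. A slot which is not a real link creates a new vertex. We name this vertex $(z,i)$, where $z$ is the site and $i$ is the number of earlier slots with site $z$. A slot \emph{visits} the vertex it creates, if any, and the vertex it is linked to, if any. Two moves \emph{conflict} if they share a site or visit a common vertex.

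Exchanging two consecutive moves which do not conflict gives another valid sequence, with the same names and the same final graph. A \emph{diagram} $X$ is an equivalence class of sequences under these exchanges. We write $M(X)$ for its final graph, $|X|$ for its number of moves, and $w(X)$ for the product of their weights. Its \emph{size} is $e(M(X))$, the total number of edges in its pieces. A diagram of size $K$ has at most $2K$ slots. Its \emph{components} are the connected components of the conflict relation.

The moves of $X$ are partially ordered by the transitive closure of ``is earlier than and conflicts with''. Let $\max X$ be the set of maximal moves. No two of them conflict, so every $I\subseteq\max X$ forms a step on $M(X-I)$. Conversely, applying a step to $M(X')$ adds a set of maximal moves to $X'$. This gives a bijection between pairs (diagram $X'$, step on $M(X')$) and pairs (diagram $X$, subset $I\subseteq\max X$).

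Let $\cA$ be a family of diagrams with at most $m$ slots each, which contains the empty diagram and is closed under removing maximal moves. Define
$$
\alpha(X)=\sum_{I\subseteq\max X}(-1)^{|X|-|I|}\,\mathbf 1[X-I\in\cA].
$$
Then $\alpha(\emptyset)=1$, and $|\alpha(X)|\le2^K$ if $X$ has size $K$. If $\alpha(X)\ne0$, then $X-\max X\in\cA$.

\begin{lemma}\label{lem:identity}
If $|Y|=m$, then $\displaystyle f_H:=\sum_X\alpha(X)w(X)\av{M(X)}\in\cI_H$.
\end{lemma}

\begin{proof}
By the bijection above,
$$
f_H=\sum_{X'\in\cA}(-1)^{|X'|}w(X')\sum_\gamma w(\gamma)\av{M(X')\oplus\gamma}.
$$
As $v(M(X'))\le m$, each inner sum lies in $\cI_H$ by Lemma~\ref{lem:step}.
\end{proof}

\subsection{Counting diagrams}

We encode a diagram by drawing three kinds of \emph{pointers} between its slots.
\begin{itemize}
\item \emph{Link pointers.} Each link $z$ points to the last earlier slot that visits $\lambda(z)$. One extra bit says which of the vertices visited by that slot is meant.
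\item \emph{Tie pointers.} In each cycle of each permutation $\sigma$, all links $z$ but one point to $\sigma(z)$.
\item \emph{Site pointers.} These lead from a slot to an earlier slot with the same site, and are chosen as follows. The \emph{level} of a move is the number of moves in a longest chain ending with it. For each move of level $t>1$, choose a conflicting move of level $t-1$. If the two visit a common vertex, then no move visits it in between, so a link pointer already joins them. Otherwise they share a site, and we draw a site pointer there. At most one such pointer leaves each move and it goes down a level, so these pointers form a forest on the pieces. Extend it to a maximal forest of site pointers.
\end{itemize}

The pieces, the real and virtual marks and the pointers determine the diagram. Indeed, the tie pointers give the permutations and hence the moves. The level of a move is the number of moves on a longest path of link and site pointers starting from it. Listing the moves by level puts them in a valid order, and the link pointers then give the maps $\lambda$.

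We record two more properties. The pieces of each component are connected by pointers. And by Lemma~\ref{lem:kappa}, a diagram of size $K$ with $\ell$ link and tie pointers satisfies
\begin{equation}\label{eq:weight}
|w(X)|\le O(1)^Km^{-\ell}.
\end{equation}

A \emph{record} is a numbered list of connected subgraphs of $H$, with a bounded number of bits attached to each slot, and with a set of pointers in which the site pointers form a forest. Numbering the $a$ pieces of a diagram in all possible ways gives $a!$ different records.

\begin{lemma}\label{lem:records}
Let $b\le5K$. The number of records with $K$ edges, $a$ pieces and $b$ pointers, of which $\ell$ are not site pointers, is at most $O(1)^K\,a!\,n^\ell(n/K)^{a-b}$.
\end{lemma}

\begin{proof}
Number the slots of each piece according to a fixed order of $V(H)$. There are $O(1)^K$ ways to choose the number of edges and slots of each piece, the bits, and the number of pointers of each kind leaving each slot. There are at most $(2K)^b$ choices for the targets of the pointers.

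The forest of site pointers has $a-(b-\ell)$ trees. In each tree we choose one site of one piece, in at most $n$ ways, and then reveal the pieces along the tree. Each piece contains a site which is already known, so there are $O(1)^K$ choices for all pieces together. The total is $O(1)^KK^bn^{a-b+\ell}$, and $K^a\le\ee^Ka!$.
\end{proof}

\section{Almost-spanning universality}\label{sec:almost}

Theorem~\ref{thm:almost} follows from a probability bound for one graph that is strong enough for a union bound.

\begin{lemma}\label{lem:tail}
For every $\Delta$ there is a constant $C$ such that the following holds. Let $H\in\cH(n-m,\Delta)$, let $\theta=n/m$, and let $N\ge1$ be an integer. Suppose that $\mu_p(F)\ge\theta^{3\Delta}N$ for every connected $F\subseteq H$. If $P\ge Cp$, then $G_{n,P}$ is $H$-free with probability at most $\ee^{-Nm}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
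Apply Lemma~\ref{lem:tail} with $3\Delta p$ in place of $p$ and with $N=\lceil2\Delta\theta\log n\rceil$. Each of the at most $n^{\Delta n}$ graphs is missing with probability at most $n^{-2\Delta n}$.
\end{proof}

To prove Lemma~\ref{lem:tail} we find a polynomial $h$ with $1-h\in\cI_H$, all of whose monomials have degree greater than $m/2$. Then also $1-h^N\in\cI_H$, and we show that $h^N$ is very small on average. Substituting numbers for the variables would allow the $N$ factors to reuse the same few edges. We therefore evaluate polynomials differently in this section.

Let $G$ be the random multigraph whose edge multiplicities $G_e$ are independent Poisson variables with mean $P$. Its underlying simple graph can be coupled to lie inside $G_{n,P}$. Define a linear map $\Phi$ on polynomials by
$$
\Phi\Bigl(\prod_ex_e^{k_e}\Bigr)=\prod_e(G_e)_{k_e}P^{-k_e}.
$$
If $G$ is $H$-free, then $\Phi$ vanishes on $\cI_H$. For a multiset $T$ of edges, let $T!$ be the product of the factorials of its multiplicities. We have
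\begin{equation}\label{eq:charlier}
\E|\Phi(y^T)|\le2^{|T|},\qquad \E\bigl[\Phi(y^T)\Phi(y^{T'})\bigr]=\mathbf 1[T=T']\,T!\,P^{-|T|}.
\end{equation}
The first bound holds because $\Phi(x^T)$ is non-negative with mean $1$. The second is the orthogonality of the Charlier polynomials. It follows from $\sum_k\Phi(y_e^k)s^k/k!=\ee^{-s}(1+s/P)^{G_e}$, since the product of two such series, at $s$ and $s'$, has mean $\ee^{ss'/P}$.

\begin{lemma}\label{lem:product}
For every $\eps>0$ there is $C=C(\Delta,\eps)$ such that the following holds under the assumptions of Lemma~\ref{lem:tail}. Let $M_1,\dots,M_N$ be non-empty graphs with at most $n$ vertices each, whose components are isomorphic to connected subgraphs of $H$. If they have $K$ edges and $a$ components in total and $P\ge Cp$, then
$$
\E\,\bigl|\Phi\bigl(\av{M_1}\cdots\av{M_N}\bigr)\bigr|\le\eps^K\theta^{-a}.
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
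Add isolated vertices to $H$ until it has $n$ vertices, and let $Y$ consist of $m$ of them. Then no diagram has links, all weights are $1$, and $M(X)$ is the disjoint union of the pieces of $X$. Let $\cA$ consist of all diagrams with at most $m$ slots. Clearly $\alpha(X)=0$ for every non-empty $X\in\cA$.

By Lemma~\ref{lem:identity} we have $1-h\in\cI_H$, where $h=-\sum_{X\ne\emptyset}\alpha(X)\av{M(X)}$. Every diagram contributing to $h$ has more than $m$ slots and at most $m+(n-m)=n$ slots. In particular its size $K$ exceeds $m/2$. By Lemma~\ref{lem:records}, the number of such diagrams of size $K$ with $a$ pieces is at most $O(1)^K\max\{1,n/K\}^a\le O(1)^K\theta^a$.

If $G$ is $H$-free, then $\Phi(h^N)=1$. Expanding $h^N$ and applying Lemma~\ref{lem:product}, we see that this has probability at most
$$
\E|\Phi(h^N)|\le\Bigl(\sum_{K>m/2}O(1)^K\eps^K\Bigr)^N\le\ee^{-Nm},
$$
provided $\eps$ is small enough in terms of $\Delta$.
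\end{proof}

It remains to prove Lemma~\ref{lem:product}. The point is that a union of random copies of $M_1,\dots,M_N$ rarely has many decompositions into such copies. We show this by a change of measure, similar to those used for read-$k$ families \cite{GLSS}.

\begin{proof}[Proof of Lemma~\ref{lem:product}]
Let $\mathcal V$ be the disjoint union of the sets $V(M_i)$, and let $V=|\mathcal V|\le2K$. Call a labelling $\omega\in[n]^{\mathcal V}$ \emph{proper} if it is injective on each $V(M_i)$. The proper labellings have density at least $\ee^{-V}$. For proper $\omega$ let $T(\omega)$ be the multiset union of the graphs $\omega(M_i)$. Then
$$
\av{M_1}\cdots\av{M_N}=\sum_T\pi_Ty^T,
$$
where $\pi$ is the distribution of $T(\omega)$ for a uniformly random proper $\omega$.

Let $R(\omega)$ be the number of pairs $(\omega',\tau)$, where $\omega'$ is proper and $\tau$ is a permutation of the $K$ edges with $\omega'(e)=\omega(\tau(e))$ for all $e$. Writing $T=T(\omega)$, we have
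\begin{equation}\label{eq:R}
\pi_T\,T!\le\ee^Vn^{-V}R(\omega).
\end{equation}
Let $A$ be a large constant, and let $\cB$ be the set of proper $\omega$ with $R(\omega)>n^V(Ap)^K\theta^{-2a}$. Membership of $\cB$ depends only on $T(\omega)$. We claim that the density $\beta=|\cB|/n^V$ satisfies
\begin{equation}\label{eq:beta}
\beta\le O(1)^KA^{-K/\Delta}\theta^{-a}.
\end{equation}

This implies the lemma. By the first part of \eqref{eq:charlier}, the multisets $T$ coming from $\cB$ contribute at most $2^K\ee^V\beta$ to the expectation. By the second part and \eqref{eq:R}, the sum over the other $T$ has second moment
$$
\sum\pi_T^2\,T!\,P^{-K}\le(\ee^2Ap/P)^K\theta^{-2a}.
$$
It now suffices to choose first $A$ and then $C$ large.

\medskip\noindent\textbf{Readings.}
A \emph{reading} $\xi$ of $M_i$ is a partition of its edges into connected parts, together with an embedding of each part into one of $M_1,\dots,M_N$, such that the images are vertex-disjoint. Let $S(\xi)\subseteq\mathcal V$ be the union of the images. The reading is \emph{consistent} with a labelling if, for each vertex of $M_i$, all its images have the same label. For a uniformly random labelling this has probability $q(\xi)=n^{v(M_i)-|S(\xi)|}$.

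There are $O(1)^{e(M_i)}$ partitions into connected parts, since such a partition is determined by its restrictions to the edges at each vertex. A part $F$ has at most $Nn\Delta^{e(F)}$ embeddings, and by assumption $Nn^{1-v(F)}\le\theta^{-3\Delta}p^{e(F)}$. If $M_i$ has $a_i$ components, then there are at least $a_i$ parts. Hence
\begin{equation}\label{eq:first}
\sum_\xi q(\xi)\le O(1)^{e(M_i)}n^{v(M_i)}p^{e(M_i)}\theta^{-3\Delta a_i}.
\end{equation}

A pair $(\omega',\tau)$ counted by $R(\omega)$ gives a reading $\xi_i$ of each $M_i$. Its parts are the components of the edge sets $E(M_i)\cap\tau^{-1}(E(M_k))$, for $k\le N$, and they are embedded by matching the labels $\omega'$ with the labels $\omega$. These readings are consistent with $\omega$ and determine the pair. As $\tau$ is a bijection, each element of $\mathcal V$ lies in at most $\Delta$ of the sets $S(\xi_i)$.

\medskip\noindent\textbf{Change of measure.}
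Suppose that $\cB\ne\emptyset$, order $\mathcal V$, and let $\omega$ be uniform on $\cB$. For $s\in\mathcal V$, let $\rho_s$ be $n$ times the conditional probability of the observed value of $\omega_s$ given the earlier coordinates. Then $\prod_s\rho_s=1/\beta$ and $\E\rho_s^{-1}\le1$. For every reading $\xi$,
$$
\E\Bigl[\mathbf 1[\xi\text{ is consistent with }\omega]\prod_{s\in S(\xi)}\rho_s^{-1}\Bigr]\le q(\xi).
$$
Indeed, the left-hand side is the sum of $n^{-|S(\xi)|}\prod_{s\notin S(\xi)}(\rho_s/n)$ over the consistent $\omega\in\cB$. For fixed labels on $S(\xi)$ the products sum to at most $1$, as one sees by summing out the other coordinates from last to first.

Let $Z_i$ be the sum of $\prod_{s\in S(\xi)}\rho_s^{-1}$ over the readings $\xi$ of $M_i$ that are consistent with $\omega$. Then $\E Z_i$ is bounded by \eqref{eq:first}. Since each $s$ lies in at most $\Delta$ of the sets $S(\xi_i)$,
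$$
R(\omega)\le\prod_s\max\{1,\rho_s\}^\Delta\prod_iZ_i .
$$
Take logarithms and expectations. Using Jensen's inequality and $\log\max\{1,\rho\}\le\log\rho+1/\rho$, we get
$$
\log\bigl(n^V(Ap)^K\theta^{-2a}\bigr)\le\Delta\bigl(\log(1/\beta)+V\bigr)+\log\bigl(O(1)^Kn^Vp^K\theta^{-3\Delta a}\bigr).
$$
As $3\Delta-2\ge\Delta$, this gives \eqref{eq:beta}.
\end{proof}

\section{Spanning universality}\label{sec:span}

A union bound over all $H$ is no longer possible, because $G_{n,P}$ has an isolated vertex with probability at least $(1-P)^n$. Instead we split $f_H-1$ into terms, each depending only on a subgraph of $H$, and take a union bound over those subgraphs.

There is a second difficulty. The sites of $Y$ now have edges, so successive moves pile pieces up on the same vertex of $M(X)$. A pile of $j$ pieces is harmless as long as $\mu_p(F)\ge j$ for all connected $F\subseteq H$, so we must stop cancelling at about $j=\log n$. This is just enough, since a component with $\log n$ edges can pay for the $n$ choices of its position.

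In this section $m=\lfloor n/(\Delta+1)\rfloor$ and $j=\lceil\log n\rceil$. The \emph{incidence graph} of a component of a diagram $X$ joins each of its pieces to the vertices of $M(X)$ that the piece contains. The component is \emph{tame} if it has at most $j$ edges and its incidence graph is a forest. Otherwise it is \emph{wild}. Let $\cA$ consist of the diagrams with at most $m$ slots whose components are all tame. This family is closed under removing maximal moves.

Call a non-empty diagram $X$ \emph{surviving} if $\alpha(X)\ne0$. Such a diagram has the following properties.
\begin{enumerate}
\item[(S1)] $X-\max X\in\cA$.
\item[(S2)] Either $X$ has more than $m$ slots, or all its components are wild.
\end{enumerate}
We have already seen (S1). For (S2), suppose that $X$ has at most $m$ slots and a tame component, and fix a maximal move of that component. Adding this move to $I$, or removing it from $I$, does not affect whether $X-I\in\cA$. Hence $\alpha(X)=0$.

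The main estimate says that the surviving diagrams have small total weight and are well spread. It makes no assumption on $|Y|$.

\begin{lemma}\label{lem:spread}
Suppose that $\mu_p(F)\ge\log n$ for every connected $F\subseteq H$. Then for every $K\ge1$ and every graph $J$ without isolated vertices, including the empty graph,
$$
\sum_X|w(X)|\,\inj(J,M(X))\le O(1)^Kn^{v(J)}p^{e(J)},
$$
where the sum is over the surviving diagrams of size $K$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p=p^*(\cH)$, let $r$ be an even integer with $2\log D\le r\le4\log D$, and let $L$ be a large constant. By monotonicity we may assume that $P=Lrp\le1$. Add isolated vertices so that each $H\in\cH$ has $n$ vertices, and choose in it an independent set $Y$ of size $m$.

For $U\subseteq H$, let $g_K(U)$ be the sum of $\alpha(X)w(X)\av{M(X)}$ over the diagrams of size $K$ whose pieces have union $U$. Then
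\begin{equation}\label{eq:split}
f_H=1+\sum_{K\ge1}\ \sum_{\emptyset\ne U\subseteq H,\ e(U)\le K}g_K(U).
\end{equation}
The polynomial $g_K(U)$ depends only on the \emph{type} of $U$, that is, on the isomorphism class of $U$ with the set $V(U)\cap Y$ distinguished. Over the whole family there are at most $2^{k-1}D^k4^k$ types with $k$ edges, and so at most $(8D)^K$ types with at most $K$ edges.

Fix such a type $U$, with $c$ components. Let $H^*$ consist of $\lfloor n/v(U)\rfloor$ disjoint copies of $U$, padded with isolated vertices, and let $Y^*$ be the set of distinguished sites. By choosing a copy for each component of $U$ separately, we find at least $(n/2v(U))^c$ subgraphs of $H^*$ of the same type as $U$. Moreover,
$$
\binom nc\le\Bigl(\frac{\ee n}c\Bigr)^c\le O(1)^K\Bigl(\frac n{2v(U)}\Bigr)^c .
$$
For $J\subseteq E(K_n)$, the coefficients in $\av M$ of the monomials containing $J$ sum to at most $\inj(J,M)/(n)_{v(J)}$. Thus Lemma~\ref{lem:spread}, applied to $H^*$ and $Y^*$, shows that $\binom ncg_K(U)$ satisfies the assumption of Lemma~\ref{lem:moment} with $A=O(1)^K$.

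Let $\eps=\eps(\Delta)>0$ be small, and let $L$ be large in terms of $\Delta$ and $\eps$. By Lemma~\ref{lem:moment} and Markov's inequality, the value of $g_K(U)$ at $G_{n,P}$ satisfies
$$
\Pr\Bigl[\tbinom nc|g_K(U)|\ge\eps^K\Bigr]\le\ee^{-4rK}\le D^{-8K}.
$$
Since $\sum_{K\ge1}(8D)^KD^{-8K}\le1/D$, with probability at least $1-1/D$ we have $|g_K(U)|<\eps^K/\binom nc$ for all $K$ and all types $U$.

Suppose that this holds, and let $H\in\cH$. The graph $H$ has at most $O(1)^K\binom nc$ subgraphs with $c$ components and at most $K$ edges. So \eqref{eq:split} gives
$$
|f_H-1|\le\sum_{K\ge1}O(1)^K\eps^K<1 .
$$
Thus $f_H\in\cI_H$ has non-zero value at $G_{n,P}$, and therefore $G_{n,P}$ contains $H$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:spread}}

We may assume that $e(J)\le K$. Consider a surviving diagram $X$ of size $K$ and an embedding $\varphi$ of $J$ into $M(X)$. Put $X_0=X-\max X$. The pieces of the maximal moves are vertex-disjoint in $M(X)$, and form a copy of a subgraph $F\subseteq H$. Let $J_1$ consist of the edges of $J$ mapped into this copy, and let $J_2$ consist of the edges mapped into $M(X_0)$.

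At the cost of a factor $2^K$ we fix $J_1$ and $J_2$. Suppose that they have $c_1$ and $c_2$ components and share $t$ vertices. A \emph{block} of $J_2$ is a bridge or a maximal $2$-connected subgraph, and we let $\Pi$ be the product of $\mu_p(B)$ over all blocks $B$ of $J_2$.

Each shared vertex $u$ corresponds to a real link from a maximal move to $\varphi(u)$. We call the pointers of these $t$ links \emph{forced}. We encode $(X,\varphi)$ by
\begin{enumerate}
\item[(i)] a record of $X$ with the forced pointers deleted and the maximal moves marked;
\item[(ii)] the induced embeddings of $J_1$ into $F$ and of $J_2$ into $M(X_0)$.
\end{enumerate}
The data in (i) determine $X_0$ and $F$. The data in (ii) then determine the forced pointers, and hence $X$ and $\varphi$.

\medskip\noindent\textbf{Counting the embeddings.}
Given (i), there are at most $(2K)^{c_1}\Delta^{e(J_1)}$ embeddings of $J_1$ into $F$.

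Now consider $J_2$. By (S1), all incidence graphs of $X_0$ are forests. Hence every cycle of $M(X_0)$ lies within one piece, and so every block of $J_2$ is mapped into one piece. Choose the image of one vertex in each component of $J_2$, in at most $(2K)^{c_2}$ ways. Then embed the blocks one at a time, so that each block $B$ has a vertex whose image is already known. That image lies in at most $j$ pieces, since the components of $X_0$ have at most $j$ edges. So there are at most $j\Delta^{e(B)}$ ways to embed $B$. If there is at least one, then $B$ is isomorphic to a subgraph of $H$, and thus $j\le2\mu_p(B)$. Altogether, the number of choices for (ii) is at most
\begin{equation}\label{eq:emb}
O(1)^KK^{c_1+c_2}\,\Pi .
\end{equation}

\medskip\noindent\textbf{Counting the records.}
Suppose that the record in (i) has $a$ pieces and $b$ pointers, of which $\ell$ are not site pointers. By \eqref{eq:weight} we have $|w(X)|\le O(1)^Kn^{-\ell-t}$. Each pair $(X,\varphi)$ has $a!$ encodings. By Lemma~\ref{lem:records} and \eqref{eq:emb}, the pairs with these parameters have total weight at most
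\begin{equation}\label{eq:total}
O(1)^K(n/K)^{a-b}K^{c_1+c_2}n^{-t}\,\Pi .
\end{equation}
We claim that, whenever such a pair exists,
\begin{equation}\label{eq:claim}
(n/K)^{a-b}K^{c_1+c_2}\le O(1)^Kn^{c_1+c_2}.
\end{equation}

If $X$ has more than $m$ slots, then $m/2<K\le\Delta n$, where the upper bound uses (S1). In this case $n/K$ is bounded above and below by constants. Since $a,b,c_1,c_2=O(K)$, the claim follows.

Otherwise $K\le n$ and, by (S2), all components of $X$ are wild. Consider the multigraph on the pieces formed by the $b$ remaining pointers, and call its components \emph{clusters}. Then $a-b$ is at most the number of acyclic clusters.

In $X_0$, the slots visiting any given vertex are joined into a path by link pointers, none of which is forced. So each component of $J_2$ is mapped into a single cluster. Each component of $J_1$ is mapped into a single piece. Thus at most $c_1+c_2$ clusters contain an edge of $\varphi(J)$. Moreover, both ends of every forced pointer lie in such clusters.

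Every other cluster is therefore a whole component of $X$, with all its pointers, and so is wild. If its incidence graph has a cycle, then following the paths of link pointers at the vertices of this cycle gives a closed walk which repeats no pointer. The cluster then contains a cycle. Hence, if the cluster is acyclic, it has more than $j$ edges. We conclude that
$$
a-b\le c_1+c_2+K/j .
$$
As $n^{K/j}\le\ee^K$, this proves \eqref{eq:claim}.

\medskip\noindent\textbf{Conclusion.}
Summing \eqref{eq:total} over the $O(K^3)$ values of $(a,b,\ell)$ gives at most $O(1)^Kn^{c_1+c_2-t}\,\Pi$. If this sum is non-empty, then the components of $J_1$ are isomorphic to subgraphs of $H$, so $n^{c_1}\le n^{v(J_1)}p^{e(J_1)}$. By the block decomposition, $n^{c_2}\Pi=n^{v(J_2)}p^{e(J_2)}$. Finally, $v(J)=v(J_1)+v(J_2)-t$. Therefore $n^{c_1+c_2-t}\,\Pi\le n^{v(J)}p^{e(J)}$, as required. \qed

\section{Thresholds for classes of graphs}\label{sec:classes}

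Universality is a monotone property, so it has a threshold by the theorem of Bollob\'as and Thomason \cite{BT}. To bound the threshold from below, it is enough to find a density at which universality fails with probability at least $1/2$.

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
The upper bound in (a) is Theorem~\ref{thm:main} with $D=n^2$.

For (b), Norine, Seymour, Thomas and Wollan \cite{NSTW} proved that a proper minor-closed class has at most $v!\,A^v$ labelled members on $v$ vertices, for some constant $A$. A connected graph with $v$ vertices and maximum degree at most $\Delta$ has at most $v\Delta^v$ automorphisms. So $\cC_n$ has growth bounded independently of $n$, and Theorem~\ref{thm:main} applies with $D$ tending to infinity arbitrarily slowly.

For the lower bound, let $F$ attain the maximum in the definition of $p^*=p^*(\cC_n)$, and suppose that it has $v$ vertices and $k$ edges. Let $p=cp^*$ for a small constant $c>0$, so that $\mu_p(F)=c^k\log n$. We show that, with probability at least $1/2$, the graph $G=G_{n,p}$ does not contain $\lfloor n/v\rfloor$ disjoint copies of $F$.

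If $k\ge\log\log n$, then the expected number of copies of $F$ is at most $c^kn\log n\le(\ee c)^kn$. As $\lfloor n/v\rfloor\ge n/(4k)$, Markov's inequality suffices.

If $k<\log\log n$, fix a set $W$ of $\lceil n^{1/3}\rceil$ vertices. The expected number of copies of $F$ with at least two vertices in $W$ is at most $v^2|W|^2(\log n)/n=o(1)$. Condition on $G-W$, and let $Q$ be the conditional expected number of copies that meet $W$ exactly in a given vertex. We have $\E Q\le vc^k\log n$, so $Q\le(\log n)/10$ with probability at least $0.9$. In that case, by Harris's inequality, each vertex of $W$ lies in no such copy with probability at least $\ee^{-2Q}\ge n^{-1/5}$, independently of the others. Hence, with probability at least $0.9-o(1)$, more than $v$ vertices lie in no copy of $F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
A connected $d$-degenerate graph $F$ has at most $d(v(F)-1)-(d-1)$ edges. So $\mu_p(F)\ge n^{1/2}$ for $p=n^{-1/d}$. This covers graphs of treewidth at most $d$. Similarly, Euler's formula gives $\mu_p(F)\ge n^{2/3}$ for connected planar $F$ and $p=n^{-1/3}$. The upper bounds now follow from Corollary~\ref{cor:classes}, Theorem~\ref{thm:almost} and Theorem~\ref{thm:main}, respectively.

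For the lower bounds, consider the $d$-th power of a path with $v=\lceil n/2\rceil$ vertices. It has treewidth $d$, maximum degree $2d$ and $dv-O(1)$ edges, and it is planar for $d=3$. For $p=n^{-1/d}/2$, its expected number of copies is at most $n^{O(1)}2^{-dv}=o(1)$.
\end{proof}

\section{Concluding remarks}

We conjecture that $p^*(\cC_n)$ is a threshold for every class $\cC$ as in Corollary~\ref{cor:classes}, with no assumption on its growth. This includes the conjecture for $\cH(n,\Delta)$. It would also give the threshold $n^{-1/d}$ for $\cH(n,d,\Delta)$ when $d\ge2$ and $\Delta\ge2d$.

Each of our two arguments overcomes one of the two obstacles to this conjecture. The proof of Theorem~\ref{thm:almost} copes with any number of graphs at no cost in $p$. But its probability bound is false for spanning graphs, because of isolated vertices. The proof of Theorem~\ref{thm:main} copes with such local obstructions, but it pays for the number of graphs through the factor $r$ in Lemma~\ref{lem:moment}. We do not know how to combine the two.

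\appendix
\section{Proof of Lemma~\ref{lem:kappa}}

Let $\Psi(z)=\sum_{a=0}^mz^a/(a!\,(m)_a)$. Define $\kappa_1,\dots,\kappa_m$ by
$$
\Psi(z)\equiv\exp\Bigl(\sum_{s=1}^m\kappa_sz^s/s\Bigr)\pmod{z^{m+1}},
$$
and put $\kappa_s=0$ for $s>m$. The required identity is then the exponential formula for permutations.

Comparing coefficients gives $m\Psi'-z\Psi''\equiv\Psi\pmod{z^m}$. Hence $u=\Psi'/\Psi\equiv\sum_{s<m}\kappa_{s+1}z^s$ satisfies $mu-z(u'+u^2)\equiv1\pmod{z^m}$. That is, $\kappa_1=1/m$ and
$$
(m-s)\kappa_{s+1}=\sum_{a+b=s-1}\kappa_{a+1}\kappa_{b+1}\qquad(1\le s<m).
$$
Let $\mathrm{Cat}_s\le4^s$ be the Catalan numbers. Since $(m-1)_a(m-1)_b\ge(m-1)_{a+b}$, induction on $s$ gives
$$
0\le\kappa_{s+1}\le\frac{\mathrm{Cat}_s}{m^{s+1}(m-1)_s}.
$$
Thus $\kappa_s\le4^{s-1}m^{1-s}/(m)_s\le(4\ee)^sm^{1-2s}$ for all $s\le m$. \qed

\end{document}
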